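\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Int}{int}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Monodromy and vanishing cycles for very ample linear systems}
\author{Claude}
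\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a very ample line bundle with $h^0(L)\ge 37$ on a smooth simply connected projective surface. We prove that, unless the smooth curves in $|L|$ are hyperelliptic, their topological monodromy group is the full $r$-spin mapping class group determined by the maximal root of the adjoint bundle. No separation of higher jets is assumed. The proof encodes the possible failure of this statement in a covering space of the curve, and then extends that covering over the ambient surface.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth simply connected complex projective surface, let $L$ be a very ample line bundle on $X$, and let $C\in|L|$ be a smooth curve of genus $g$. The family of smooth members of $|L|$ has a \emph{topological monodromy group}
\[
\Gamma=\Gamma_L\le\Mod(C).
\]
Suppose $g\ge2$, and let $r$ be the largest integer such that $K_X\otimes L$ has an $r^{th}$ root. The root is unique and restricts to an $r$-spin structure $\phi_L$ on $C$. The group $\Gamma_L$ is contained in its stabilizer $\Mod(C)[\phi_L]$.

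Banerjee and Salter \cite{BS24} proved that this containment is an equality for complete intersection curves, following work on toric surfaces by Cr\'etois--Lang \cite{CL} and Salter \cite{Sal}. They conjectured equality for high powers of an ample bundle. They also asked whether the containment can be strict for a very ample bundle with non-hyperelliptic sections. In \cite{BS25} they proved equality whenever $L$ is the product of a $6$-jet ample bundle and a very ample one.

We show that very ampleness suffices once the linear system has more than a fixed number of sections. In this paper a curve is \emph{hyperelliptic} if it has a map of degree at most two onto $\PP^1$.

\begin{maintheorem}\label{thm:A}
Let $X$ be a smooth simply connected projective surface, and let $L$ be a very ample line bundle with $h^0(L)\ge37$. If the general member of $|L|$ is not hyperelliptic, then
\[
\Gamma_L=\Mod(C)[\phi_L].
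\]
\end{maintheorem}

Hyperelliptic families of genus at least three have monodromy of infinite index, so they must be excluded. Some hypothesis on $\pi_1(X)$ is also necessary \cite{Ban}. Theorem~\ref{thm:A} follows from two geometric criteria, in which the number of sections plays no role.

\begin{maintheorem}\label{thm:B}
Let $X$ be a smooth simply connected projective surface and let $L$ be very ample. Then $\Gamma_L=\Mod(C)[\phi_L]$ in each of the following cases.
\begin{enumerate}
\item[(i)] There are a point $x\in X$ and a net $V\subset|L|$ such that every member of $V$ has an isolated singularity of multiplicity at least $5$ at $x$, and no curve through $x$ lies on two members of $V$.
\item[(ii)] There is a pencil on $X$ without fixed components, whose general member $F$ is irreducible, such that either $L\cdot F\ge4$ and $L-6F$ is effective, or $L\cdot F=3$ and $L-7F$ is effective.
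\end{enumerate}
\end{maintheorem}

\begin{remark}
The bundles of \cite{BS25} are $7$-jet ample, and every such bundle satisfies (i); see Remark~\ref{rem:jets}. On the other hand, a $k$-jet ample bundle has degree at least $k$ on every curve. Thus no hypothesis of jet ampleness beyond very ampleness covers an embedded surface that contains a line. Theorem~\ref{thm:A} applies, for example, to $\pi^*A^{\otimes m}(-E)$ on the blowup of any simply connected surface at a point, for $A$ ample and $m$ large.
\end{remark}

\para{Vanishing cycles} Regard $\phi_L$ as a $\Z/r\Z$-valued winding number function. We obtain the following answer to Donaldson's question \cite{Don} of which curves can be contracted by a nodal degeneration.

\begin{maincor}\label{cor:C}
In the setting of Theorem~\ref{thm:A} or Theorem~\ref{thm:B}, a nonseparating simple closed curve $c\subset C$ is a vanishing cycle if and only if $\phi_L(c)=0$.
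\end{maincor}

\para{Idea of proof} A simple closed curve $\beta$ of winding number $-1$ can be pushed around a framed surface without changing the framing. This fact underlies the generation theorems of \cite{Sal,CS}. The loops along which $\beta$ can be pushed \emph{by elements of $\Gamma$} form a subgroup of a fundamental group, and so define a covering space $W$. We reduce the problem to showing that $W$ is trivial.

As in \cite{Ban,BS25}, a plane curve singularity supplies a subsurface on which the monodromy is known. If a net of curves has a fixed singular point $x$, then $W$ spreads over the whole family. The curves through a point near $x$ give a section of $W$ over a line in the net. An argument of Zariski--van Kampen type then shows that $W$ comes from a covering of $X$, and so is trivial.

Two difficulties arise in the absence of jet ampleness. First, the net may have fixed components and further singular points. We remove these by splicing the singular curves near $x$ to a general perturbation away from $x$. Second, the curves that are very singular at $x$ may be nonreduced there. We show that $L$ then contains a large multiple of a pencil, and we work near a multiple fiber instead.

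\para{A conjecture} The natural statement has no bound on $h^0(L)$.

\begin{conjecture}
The conclusion of Theorem~\ref{thm:A} holds for every very ample $L$ on a simply connected surface whose general section is not hyperelliptic.
\end{conjecture}

We do not prove this. The case $h^0(L)\le4$ is contained in \cite{BS24}. In the range $5\le h^0(L)\le36$ we obtain only the cases covered by Theorem~\ref{thm:B}. The number $37$ comes from the count in Section~\ref{sec:num}, and we do not expect it to be significant.

\para{Organization} Section~\ref{sec:num} contains the count that leads from Theorem~\ref{thm:B} to Theorem~\ref{thm:A}. Section~\ref{sec:push} constructs $W$ and proves the criterion for full monodromy. The two cases of Theorem~\ref{thm:B} occupy Sections~\ref{sec:net} and \ref{sec:pencil}, and Section~\ref{sec:proof} concludes.

\section{Numerology of curves through a general point}\label{sec:num}

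Fix a very general point $x\in X$. For a line bundle $A$, let $H_k(A)\subset H^0(A)$ be the space of sections of multiplicity at least $k$ at $x$, and let $c_k(A)$ be its codimension. Since $\Pic(X)$ is countable, we may assume that every $c_k(A)$ takes its generic, that is maximal, value. We may also assume that every irreducible curve through $x$ moves in a linear system.

Let $D\ni x$ be an irreducible curve, with equation $\sigma_D$ and multiplicity $\mu$ at $x$. Set
\[
b=h^0(D)-2\ge0,\qquad d_j=h^0(L-jD)-h^0(L-(j+1)D).
\]
Thus $d_j$ is the rank of $H^0(L-jD)$ on $D$. Let $\nu(D)$ be the rank of $H_5(L)$ on $D$. The kernel of the restriction is $\sigma_DH_{5-\mu}(L-D)$, and $c_5(L)\le15$. Therefore
\begin{equation}\label{eq:nu}
\nu(D)\ge d_0-15+c_{5-\mu}(L-D).
\end{equation}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] If $d_{j+1}>0$, then $d_j\ge d_{j+1}+b$.
\item[(b)] $c_k(L-iD)\ge\sum_{m=0}^{k-1}\min(d_{i+m},k-m)$.
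\item[(c)] If $\mu\ge2$, then $b\ge2$, and some $D'\in|D|$ has multiplicity exactly $\mu-1$ at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
On an integral curve, the products of two nonzero spaces of sections, of dimensions $m$ and $n$, span a space of dimension at least $m+n-1$. Applying this to the restrictions of $H^0(D)$ and $H^0(L-(j+1)D)$ gives (a).

By maximality, it suffices to check (b) at a general point of $D$. Take coordinates $(u,v)$ there with $D=\{v=0\}$. For each $n<d_{i+m}$ there is a section of the form $v^m(u^n+O(u^{n+1}))+O(v^{m+1})$. Those with $m+n<k$ have independent $(k-1)$-jets.

For (c) we differentiate with respect to the point, as in \cite{EL}. The section $\sigma_D$ extends to a holomorphic family of sections having multiplicity at least $\mu$ at a variable point near $x$. A suitable derivative has multiplicity exactly $\mu-1$ at $x$. Iterating, we find $h^0(D)\ge3$. As $|D|$ has an irreducible member, it is not composed with a pencil, so it separates $1$-jets at $x$. Together with $\sigma_D$ this gives $h^0(D)\ge4$.
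\end{proof}

\begin{lemma}\label{lem:count}
Suppose that $h^0(L)\ge37$ and $H^0(L-6D)=0$. Then one of the following holds:
\begin{enumerate}
\item[(a)] $\nu(D)\ge3$;
\item[(b)] $\nu(D)=2$, $b=0$, and the sections divisible by $\sigma_D^2$ have codimension at least $4$ in $H_5(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $h^0(L)=d_0+\dots+d_5$. Assume that $\nu(D)\le2$, so that $d_0+c_{5-\mu}(L-D)\le17$ by \eqref{eq:nu}.

Suppose that $\mu\ge3$, and take $D'$ as in Lemma~\ref{lem:basic}(c). The space $\sigma_{D'}^{\,j}H_{5-2j}(L-jD)$ lies in $H_5(L)$, so it has rank at most $2$ on $D$. This gives $d_1\le8$, $d_2\le3$ and $d_3\le2$. Hence $h^0(L)\le17+8+3+6=34$, a contradiction.

Suppose that $\mu=2$. Then the nonzero $d_j$ decrease by at least $2$ at each step. If $d_3>0$, then $c_3(L-D)\ge6$, so $d_0\le11$ and $h^0(L)\le11+9+7+5+3+1=36$. If $d_3=0$, then $h^0(L)\ge37$ forces $d_1\ge3$. So $d_0\le14$ and $h^0(L)\le14+12+10=36$. Both are impossible.

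Thus $\mu=1$, and
\[
d_0+\sum_{j=1}^4\min(d_j,5-j)\le17.
\]
Suppose that $d_j<5-j$ for some $1\le j\le4$, and take the least such $j$. For $j=1,2,3,4$ we get $d_0\le17,13,10,8$ respectively. Then
\[
h^0(L)\le jd_0+(6-j)(4-j)\le34,
\]
again a contradiction. So $d_j\ge5-j$ for $1\le j\le4$, and $d_0\le7$.

Now $h^0(L)\ge37$ forces $d_0=7$, $b=0$ and $d_1\ge6$. By \eqref{eq:nu}, $\nu(D)=2$. The rank of $H_4(L-D)$ on $D$ is
\[
d_1-c_4(L-D)+c_3(L-2D)\ge6-10+6=2.
\]
This proves (b).
\end{proof}

\begin{lemma}\label{lem:net}
If every irreducible curve through $x$ satisfies (a) or (b) of Lemma~\ref{lem:count}, then a general net in $H_5(L)$ satisfies Theorem~\ref{thm:B}(i).
\end{lemma}

\begin{proof}
Let $Y\subset H_5(L)$ be a component of the locus of sections whose singularity at $x$ is not isolated. Its general point is $\sigma_D^2\gamma$, with $D\ni x$ irreducible. By generic smoothness, the tangent vectors to $Y$ there have the form $2\sigma_D\dot\sigma_D\gamma+\sigma_D^2\dot\gamma$. They vanish on $D$, so $Y$ has codimension at least $\nu(D)$.

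In case (b), $D$ is the only member of $|D|$ through $x$. Then all of $Y$ is divisible by $\sigma_D^2$. In both cases $Y$ has codimension at least $3$, and a general net avoids it.

Since $\nu(D)\ge2$ for every $D\ni x$, the system $H_5(L)$ has no fixed component through $x$ and contracts no curve through $x$. It is not composed with a pencil, for $x$ would then be a base point of that pencil. So its image is a surface. A general projection of this surface to $\PP^2$ is finite. Hence a general net has rank at least $2$ on every curve through $x$, as required.
\end{proof}

\begin{remark}\label{rem:jets}
If $L$ is $7$-jet ample, then $\nu(D)\ge3$ for all $D\ni x$, since the local ring of $D$ has nonzero graded pieces in degrees $5$, $6$ and $7$. So Lemma~\ref{lem:net} applies.
\end{remark}

\section{Framings, cores, and pushing}\label{sec:push}

\subsection{Background} We use the conventions of \cite[Section 3]{BS24}. The winding number function of a framing or $r$-spin structure $\phi$ satisfies
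\[
\phi(T_c(d))=\phi(d)\pm\langle c,d\rangle\phi(c),\qquad \sum\phi(c_i)=\chi(S')
\]
when the $c_i$ bound a subsurface $S'$ on their left. The sign in the first formula depends only on conventions. A nonseparating curve of winding number $0$ is \emph{admissible}. For a framed surface $S$ with boundary, $\Mod(S)[\phi]$ is the stabilizer of the framing relative to $\partial S$.

A collection of curves is \emph{$E$-arboreal} if they pairwise meet at most once and their intersection graph is a tree containing $E_6$. We use the following results.

\begin{enumerate}
\item[(F1)] \cite[Theorem B]{CS}. Let $S_0$ be a regular neighborhood, of genus $5$, of an $E$-arboreal collection. Let $S_j$ be a regular neighborhood of $S_{j-1}\cup c_j$, where $c_j$ meets $S_{j-1}$ in a single nonseparating arc. If all these curves are admissible for a framing $\phi$ of $S_n$, then their twists generate $\Mod(S_n)[\phi]$.

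\item[(F2)] The change-of-coordinates principle \cite[Proposition 2.15]{CS}; see also \cite[Lemma 3.16]{BS24}. In genus at least $2$, every winding number is attained by a nonseparating curve. A framed surface of genus $5$ with connected boundary is a regular neighborhood of an $E$-arboreal collection of admissible curves. In genus at least $5$, a spin mapping class group is transitive on the nonseparating curves of each winding number.

\item[(F3)] \cite[Lemmas 3.21, 3.22 and 5.18]{BS24}. Let $g\ge5$. The framed mapping class group of $C$ minus a disk maps onto the stabilizer of a $(2g-2)$-spin structure $\xi$ on $C$. If $\rho\mid2g-2$ and $c$ is nonseparating with $\xi(c)=\rho$, then $\Mod(C)[\xi]$ and $T_c$ generate $\Mod(C)[\xi\bmod\rho]$. If the stabilizer of one spin structure lies in that of a second, then the second is a reduction of the first.

\item[(F4)] \cite[Theorem A]{PS}. Let $S$ be the Milnor fiber of an isolated plane curve singularity, of genus at least $5$ and not of type $A_n$ or $D_n$. Its geometric monodromy group is $\Mod(S)[\phi]$, where $\phi$ is the Hamiltonian framing.
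\end{enumerate}

The geometric monodromy group of a singularity is the monodromy group of any morsification. From Lefschetz theory \cite{Lam}, we recall that $\Gamma$ is generated by the twists about the vanishing cycles of a general pencil. These cycles are conjugate under $\Gamma$, and their thimbles generate $H_2(X,C)$. As $H_1(X)=0$, the vanishing cycles span $H_1(C)$. So for $g>0$ they are nonseparating, and the general singular member of $|L|$ is irreducible with one node.

\subsection{Cores} Every smooth member of $|L|$ carries its own copy of $\Gamma$, and parallel transport identifies these copies.

\begin{definition}
A connected framed subsurface $(S,\phi)$ of $C$ is \emph{full} if it has genus at least $5$ and $\Gamma$ contains the image of $\Mod(S)[\phi]$. A \emph{core} is a connected subsurface of genus at least $2$ of a full subsurface, with the induced framing.
\end{definition}

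Milnor fibers will always carry their Hamiltonian framings.

\begin{lemma}\label{lem:milnor}
Let $\sigma\in|L|$ have an isolated singularity at $x$, with Milnor ball $B$, and let $C\in|L|$ be smooth and close to $\sigma$. Then $\Gamma$ contains the geometric monodromy group of $C\cap B$. If the multiplicity is at least $5$, then $C\cap B$ is full.
\end{lemma}

\begin{proof}
A general pencil passing close to $\sigma$ morsifies the singularity. The vanishing cycles of this morsification are vanishing cycles for $|L|$, which proves the first claim. In multiplicity at least $5$ the Milnor fiber has genus at least $6$, so (F4) applies.
\end{proof}

Let $\beta\subset C$ be an oriented nonseparating simple closed curve. Cut $C$ along $\beta$, and collapse to a point $p$ the boundary circle that has the surface on its left. Call the result $C_\beta$. Pushing this circle around $\gamma\in\pi_1(C_\beta,p)$ gives a mapping class of $C$, well defined up to powers of $T_\beta$. Let
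\[
\Pi_\beta\le\pi_1(C_\beta,p)
\]
be the subgroup of those $\gamma$ for which some such mapping class lies in $\Gamma$.

For a core $S$, let $\cB(S)$ be the set of oriented curves $\beta\subset S$ that are nonseparating in $S$ and have $\phi(\beta)=-1$. It is nonempty by (F2). The following observation comes from \cite{Sal,CS}.

\begin{lemma}\label{lem:push}
If $S$ is a core and $\beta\in\cB(S)$, then $\Pi_\beta$ contains the image of $\pi_1(S_\beta,p)$.
\end{lemma}

\begin{proof}
We may assume that $S$ is full, and it suffices to treat simple loops. The push along a simple loop is $(T_{\gamma_1}T_{\gamma_2}^{-1})^{\pm1}$, where $\gamma_1,\gamma_2,\beta$ bound a pair of pants. Since $\phi(\beta)=-1$, the curves $\gamma_1$ and $\gamma_2$, oriented in parallel, have the same winding number. So the push changes the winding number of each curve or arc $z$ by a fixed multiple of $\langle\beta,z\rangle$. A power of $T_\beta$ cancels this change.
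\end{proof}

\subsection{The covering space}\label{ss:W} Let $S$ be a core. A path in $C\setminus\Int S$ with endpoints on $\partial S$ is \emph{pushable} if, for every $\beta\in\cB(S)$, closing it up by paths in $S_\beta$ gives an element of $\Pi_\beta$. By Lemma~\ref{lem:push} the choice of closing paths is irrelevant. Pushable paths are closed under composition and inversion.

For $y\in C\setminus\Int S$, let $W_y$ be the set of paths in $C\setminus\Int S$ from $\partial S$ to $y$, where $\alpha$ is identified with $\alpha'$ if $\alpha\alpha'^{-1}$ is pushable. These sets form a covering space
\[
W\to C\setminus\Int S.
\]
It has three properties.

\begin{enumerate}
\item[(W1)] It is natural under parallel transport. So for a family of curves with continuously varying cores, $W$ is a covering of the total space minus the cores. Local monodromy supported in $S$ acts trivially on it.

\item[(W2)] Suppose that $S'\supset S$ is a core with compatible framing, and that $y\in S'\setminus\Int S$. By Lemma~\ref{lem:push}, all paths from $\partial S$ to $y$ in $S'\setminus\Int S$ give the same point of $W_y$. We call it the \emph{preferred point} defined by $S'$. Enlarging $S'$ does not change it.

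\item[(W3)] Every component of $W$ contains a preferred point over $\partial S$.
\end{enumerate}

\begin{proposition}\label{prop:criterion}
Suppose that, for some core $S$, one section of $W$ passes through all the preferred points over $\partial S$. Then $\Gamma=\Mod(C)[\phi_L]$.
\end{proposition}

\begin{proof}
The hypothesis says that every path with endpoints on $\partial S$ is pushable. Fix $\beta\in\cB(S)$. By Lemma~\ref{lem:push} and van Kampen's theorem, $\Pi_\beta=\pi_1(C_\beta,p)$.

\emph{Step 1: $\Gamma$ contains a spin mapping class group.} In a full subsurface containing $S$, choose a subsurface $S_0$ of genus $5$ with connected boundary, in which $\beta$ is nonseparating. The twists about admissible curves in $S_0$ lie in $\Gamma$, and some admissible curve crosses $\beta$ once.

Any two simple arcs in $C_\beta$ from $p$ to the boundary are isotopic if $p$ is allowed to move. So the pushes act transitively on the curves crossing $\beta$ once, up to powers of $T_\beta$. Hence every curve $c$ crossing $\beta$ once has an image $T_\beta^k(c)$ whose twist lies in $\Gamma$.

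Now attach handles to $S_0$, one at a time, until the complement is a disk. At each stage, close up the core arc of the handle by an arc in $S_{j-1}$ that crosses $\beta$ once. After applying a power of $T_\beta$, we obtain a curve $c_j$ with $T_{c_j}\in\Gamma$ that meets $S_{j-1}$ in one nonseparating arc. Extend the framing over the handle so that $c_j$ is admissible. By (F1), (F2) and (F3), $\Gamma$ contains $\Mod(C)[\xi]$ for some $(2g-2)$-spin structure $\xi$.

\emph{Step 2: $\Gamma$ is a spin mapping class group.} Consider the set of values $\xi(c)$ for nonseparating $c$ with $T_c\in\Gamma$. By (F2), the twist about every nonseparating curve with such a value lies in $\Gamma$. Applying twist-linearity to two curves that cross once shows that these values form a subgroup $\rho\Z/(2g-2)\Z$. By (F3), $\Gamma$ contains $\Mod(C)[\xi\bmod\rho]$. The two groups are equal, since $\Gamma$ is generated by twists about nonseparating curves.

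\emph{Step 3: identifying the spin structure.} Let $Y\to X$ be the circle bundle of $(K_X\otimes L)^{-1}$. Its restriction to $C$ is the unit tangent bundle $UTC$. The group $H_1(Y)\cong\Z/r\Z$ is generated by the fiber, and $\phi_L$ is the map $H_1(UTC)\to H_1(Y)$. By the Gysin sequence, $H_2(Y,UTC)\cong H_2(X,C)$, which is generated by thimbles.

The lift of a thimble bounds the tangent lift of its vanishing cycle. Indeed, in the local model $z_1z_2=t$, the form $dz_1\wedge dz_2$ has residue $\pm dz_1/z_1$, for which the vanishing cycle has winding number $0$. So $H_1(Y)$ is the quotient of $H_1(UTC)$ by the tangent lifts of the vanishing cycles.

It follows that $\Gamma$ preserves $\phi_L$, so $\phi_L$ is a reduction of $\xi\bmod\rho$ by (F3). Conversely, $\xi\bmod\rho$ vanishes on the vanishing cycles, so it factors through $\phi_L$. The two structures therefore coincide.
\end{proof}

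\section{Nets of singular curves}\label{sec:net}

In this section we prove case (i) of Theorem~\ref{thm:B}. The hypothesis implies that $x$ is an isolated base point of $V$. It also implies that the rational map $f$ defined by $V$ is generically finite and contracts no curve through $x$. All balls in $X$ are centered at $x$ in a fixed chart.

\subsection{Setup} Choose a general line $\ell\subset V$, a general $\theta\in H^0(L)$, and a general $\sigma_0\in V$. If $\sigma_1,\sigma_2$ span $\ell$, write the members of $V\setminus\ell$ as $\sigma_t=\sigma_0+t_1\sigma_1+t_2\sigma_2$. For small $\epsilon$, put
\[
C_t=\{\sigma_t+\epsilon\theta=0\},\qquad C=C_0.
\]
For $\tau\in\ell$, let $\Lambda_\tau\subset V$ be the line through $\sigma_0$ and $\tau$. The curves $C_t$ with $t\in\Lambda_\tau$ form the pencil spanned by $C$ and $\tau$. A point $y\in C$ outside the base locus of $\ell$ lies on a unique member $\tau(y)\in\ell$, and hence on every $C_t$ with $t\in\Lambda_{\tau(y)}$.

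There is a curve $K\subset V$, containing $\ell$ but not $\sigma_0$, such that over $V\setminus K$:
\begin{itemize}
\item the Milnor number of $\sigma_t$ at $x$ is constant;
\item $\sigma_t$ is smooth away from the base locus of $V$;
\item $C_t$ is smooth for small $\epsilon\ne0$, locally uniformly in $t$.
\end{itemize}
For the last condition, include in $K$ the intersection of $V$ with the other components of the discriminant in the span of $V$ and $\theta$. Over a compact subset of $V\setminus K$, the curve $C_t$ contains a continuously varying Milnor fiber $S_t$ at $x$. This is a core by Lemma~\ref{lem:milnor}, and we form $W$ with respect to it.

Call $\tau$ \emph{ordinary} if it lies on no component of $K$ other than $\ell$, and the point of $\PP^2$ dual to $\Lambda_\tau$ is general for $f$. By the latter we mean that its preimages, on a resolution of $f$, are unramified points outside the base locus of $V$. All but finitely many $\tau$ are ordinary. Fix an ordinary $\tau_*$.

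Cover $V$ by finitely many small balls, over each of which the members are transverse to the boundary of a Milnor ball of the central member. We call these Milnor balls \emph{large}. Choose balls $B\Subset B_0$ inside all the large balls, with the following properties:
\begin{itemize}
\item $B_0$ is a Milnor ball for $\sigma_0$ and contains no base point of $V$ other than $x$;
\item $B$ is a Milnor ball for every member of $\Lambda_{\tau_*}\cap K$, and contains no base point of $\Lambda_{\tau_*}$ other than $x$.
\end{itemize}

The Milnor numbers at $x$ of the members of $V$ are bounded. Let $N$ exceed them all by at least $2$. Let $\psi$ be a small general polynomial in the local coordinates, with terms of degrees $N$ and $N+1$. By finite determinacy, adding $\psi$ does not change the singularity of any $\sigma_t$ at $x$. Away from $x$, such polynomials generate $1$-jets and separate points.

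\subsection{Splicing} Near $K$, the monodromy of the curves $C_t$ does not preserve $S_t$. We therefore modify the family there.

Let $\sigma\in V$ have Milnor ball $B'\subset B$. Take a small holomorphic perturbation of $\sigma$ on $B'$ with smooth zero set, and a member of $|L|$ near $\sigma$ that is smooth outside $B'$. Both are transverse to $\partial B'$, so they can be joined along a collar. We call the result a \emph{spliced surface}.

\begin{lemma}\label{lem:splice}
The monodromy of the family of spliced surfaces lies in $\Gamma$.
\end{lemma}

\begin{proof}
The parameter space is a product $\mathcal I\times\mathcal O$ of inner and outer choices. The group $\pi_1(\mathcal I)$ acts through the geometric monodromy group of the singularity, which lies in $\Gamma$ by Lemma~\ref{lem:milnor}. The smooth members of $|L|$ near $\sigma$ map diagonally into $\mathcal I\times\mathcal O$. They form the complement of a hypersurface in $\mathcal O$, so their fundamental group surjects onto $\pi_1(\mathcal O)$. These two kinds of loops generate $\pi_1(\mathcal I\times\mathcal O)$.
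\end{proof}

So spliced surfaces also carry copies of $\Gamma$, and Section~\ref{ss:W} applies to them. Deforming the inner piece shows that the part of a spliced surface in a large ball is still full.

A \emph{datum} at $\tau_0\in\ell$ consists of:
\begin{itemize}
\item Milnor balls $B_i\subset B$ for the members $t_i$ of $\Lambda_{\tau_0}\cap K$;
\item sufficiently small disjoint balls $\cV_i\subset V$ around the $t_i$;
\item a small disk in $\ell$ around $\tau_0$, over which $\Lambda_\tau\cap K$ stays inside the $\cV_i$.
\end{itemize}
For $\tau$ in this disk, and $\epsilon,\psi$ small, define surfaces $\Sigma_t$ over $\Lambda_\tau$ as follows. Outside the $\cV_i$, put $\Sigma_t=C_t$. For $t\in\cV_i$, splice $C_t\setminus B_i$ to the curve $\{\sigma_t+\psi=0\}\cap B_i$, with its singular point $x$ replaced by the Milnor fiber $S_t$. Over $\partial\cV_i$ the two definitions are identified by linear interpolation. By (W1), the choice of smoothing at $x$ does not affect $W$.

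We omit the \emph{degenerate} parameters. These are the points of $\ell$, the points where the Milnor number at $x$ jumps, and the points where one of the two pieces has another singularity. They form an analytic curve in $\bigcup\cV_i$. So over the disk, outside finitely many values of $\tau$, the lines $\Lambda_\tau$ with their degenerate parameters removed form a locally trivial family.

If $y\in C\setminus B$ and $\tau(y)=\tau$, then $y$ is a section of the family $\Sigma_t$ over $\Lambda_\tau$. Let $G_y$ be the group of permutations of $W_y$ given by monodromy along this section.

\begin{lemma}\label{lem:indep}
Let $\tau_1$ be an ordinary point in the disk of a datum. Then this datum and any sufficiently small datum at $\tau_1$ define the same group $G_y$. This holds for $\epsilon,\psi$ small and for $\tau(y)$ near $\tau_1$, with finitely many exceptions.
\end{lemma}

\begin{proof}
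The two families are isotopic away from the balls of the smaller datum. Let $\cV'\subset\cV_i$ be such a ball, with center $t'$ and Milnor ball $B'\subset B_i$. Over $\Lambda_\tau\cap\cV'$, each family is assembled from a trivial part and the following pieces:
\begin{itemize}
\item the part inside $B'$;
\item the part outside $B_i$;
\item one piece near each singular point $z\ne x$ of $\sigma_{t'}$ in $B_i$.
\end{itemize}
Since $\theta$ and $\psi$ are general, different pieces degenerate at different parameters, for all but finitely many $\tau$. So in each family the monodromy group over $\Lambda_\tau\cap\cV'$ is generated by the monodromy groups of the separate pieces.

The first two pieces are the same for both data. The points $z$ are isolated singularities. Since $\tau_1$ is ordinary, they are not base points of $\Lambda_{\tau_1}$, and they do not occur when $t'=\tau_1$. Near $z$, the two families are the level sets of $(\sigma_0+\psi)/\sigma_\tau$ and of $(\sigma_0+\epsilon\theta)/\sigma_\tau$, where $\sigma_\tau$ is an equation of $\tau$. These are morsifications of the same singularity. So both have its geometric monodromy group as their monodromy group.
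\end{proof}

Choose a cell decomposition of $\ell$ whose $1$-skeleton consists of ordinary points, and each of whose closed faces lies in the disk of a datum. Arrange that $\tau_*$ is interior to a face whose datum is centered at $\tau_*$ and has all $B_i=B$. By Lemma~\ref{lem:indep} and compactness of the $1$-skeleton, for small $\epsilon$ and $\psi$ the groups $G_y$ from adjacent faces agree. Thus $G_y$ is defined for all but finitely many $y\in C\setminus B$, and it is preserved by transport along paths.

\begin{lemma}\label{lem:trivial}
Every $G_y$ is trivial.
\end{lemma}

\begin{proof}
The points of $W$ fixed by the groups $G_y$ form a union of components. Let $y\in C\cap(B_0\setminus B)$. For every $t$, the point $y$ and the core $S_t$ lie in the full subsurface cut out on $\Sigma_t$ by a large ball. The large balls are nested, so by (W2) they all define the same preferred point, and it varies continuously with $t$. Hence $G_y$ fixes it. Since $C\cap B_0$ is $S_0$ with a collar, (W3) shows that every component of $W$ contains such a point.
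\end{proof}

\subsection{Extending over $X$} Fix a general $\tau$ close to $\tau_*$. Let $y_1,\dots,y_d$ be the base points of the pencil $\langle C,\tau\rangle$ that are close to those base points of $\Lambda_{\tau_*}$ lying outside the base locus of $V$. They are transverse base points, and $\tau(y_k)=\tau$.

Let $X^\circ$ be obtained from $X\setminus B$ by removing the curve $\tau$ and the curves $C_t$ with $t$ degenerate. Each point of $X^\circ$ lies on a unique $C_t$, and $\Sigma_t$ agrees with $C_t$ outside $B$. So $W$ defines a covering of $X^\circ$. We show that it extends across the removed curves.

Let $t\ne\tau$ be degenerate, say $t\in\cV_i$. We claim that each irreducible component of $C_t\setminus B$ contains some $y_k$. As $C$ is general, $C_t$ is irreducible. So each such component reaches $\partial B$, near a branch of $\sigma_{t_i}$ at $x$. This branch lies on a reduced component $G$ of $\sigma_{t_i}$, which $f$ does not contract. Therefore $G$ passes through a base point of $\Lambda_{\tau_*}$ outside the base locus of $V$. A path from the branch to this point, in the smooth part of $G\setminus B$, deforms to a path in $C_t\setminus B$. This proves the claim.

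In the total space of the pencil, a meridian of $C_t$ near $y_k$ is homotopic to a loop in the section $y_k$. By Lemma~\ref{lem:trivial} it acts trivially on $W$. So the covering extends across every $C_t$.

Each irreducible component of $\tau$ meets $C$ transversely outside $B$, at a smooth point of the reduced curve. For the fixed components of $V$ this holds because $C$ is general, and the remaining component contains the $y_k$. A meridian of the component is thus a small loop in $C$ around a point over which $W$ is already a covering. So the covering extends across $\tau$ as well.

We obtain a covering of $X\setminus B$, which is simply connected. This covering is therefore trivial. The preferred points give a section over the connected set $X^\circ\cap B_0$, so they all lie on one sheet. Restricting that sheet to $C$ verifies the hypothesis of Proposition~\ref{prop:criterion}. This proves Theorem~\ref{thm:B} in case (i). \qed

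\section{Multiple fibers}\label{sec:pencil}

We now prove case (ii) of Theorem~\ref{thm:B}. Put $e=L\cdot F$. Let $a=6$ if $e\ge4$, and let $a=7$ if $e=3$.

\subsection{Setup} Let $m$ be a nonzero section of $L-aF$, with divisor $M$. Choose general members $F_0=\{s_1=0\}$ and $F_\infty=\{s_0=0\}$ of the pencil, and a general $\sigma\in H^0(L)$. On $X\setminus(M\cup F_\infty)$ define
\[
s=s_1/s_0,\qquad h=\sigma/(ms_0^a).
\]
For a polynomial $Q$ of degree at most $a$, the equation $h=Q(s)$ defines a member of $|L|$. Generality of $\sigma$ has the following consequences.

\begin{enumerate}
\item[(a)] The curve $\{\sigma=0\}$ meets each component of $M$ transversely, at smooth points of the reduced curve $M\cup F_0\cup F_\infty$.

\item[(b)] The map $(s,h)$ has finite fibers. Indeed, proportionality of $\sigma$ and $ms_0^a$ is a nontrivial condition on each special component of a member of the pencil, and it has codimension at least $2$ on a general member.

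\item[(c)] Over a small disk $\Delta\ni0$, the map $(s,h):E=s^{-1}(\Delta)\to\Delta\times\C$ is finite of degree $e$. It is simply branched along disjoint graphs $h=v_i(s)$, for $1\le i\le n$.
\end{enumerate}
In (c), finiteness holds because $\sigma$ does not vanish on $F_0\cap(M\cup F_\infty)$. Simple branching follows from biduality: apart from $ms_0^a$, the members of $\langle\sigma,ms_0^a\rangle$ that are tangent to $F_0$ are general points of its dual variety.

Subtract from $h$ the Taylor polynomial of $v_1$ of degree $a$. This changes $\sigma$ by a multiple of $m$, preserves (a)--(c), and gives $v_1(s)=O(s^{a+1})$. Let $x$ be the ramification point over $(0,0)$. Near $x$ there are coordinates $(u,s)$ with $h=u^2+v_1(s)$. Consider the curves
\[
Z_{p,q}=\{h=s^{a-1}(p+qs)\}.
\]
For $p\ne0$ they have an $A_{a-2}$ singularity at $x$. Their base locus is $\{\sigma=0\}\cap(M\cup F_0)$, and away from $x$ they are transverse to $M\cup F_0$ there. So the set $P$ of those $(p,q)$ with $p\ne0$ for which $x$ is the only singular point is nonempty and Zariski open. Smoothing $x$ gives a family of smooth curves over $P$, containing a Milnor fiber $S$ of genus $2$.

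\subsection{Full subsurfaces} Let $D_1\subset\C$ be a small disk around $v_1(0)=0$. Join it to the other $v_i(0)$ by disjoint arcs, and let $\gamma_1,\dots,\gamma_n$ be the resulting transpositions for the cover $h|_{F_0}$. They generate a transitive group on $e\ge3$ letters.

We may assume that $\gamma_i\ne\gamma_1$ for all $i>1$. For if $\gamma_i=\gamma_1$, we move the $i^{th}$ arc past its neighbors until it first passes a transposition sharing exactly one letter with $\gamma_1$. This changes only $\gamma_i$.

Consequently each pair $\{1,i\}$ lies in a set $I$ of $e-1$ indices whose transpositions form a tree on the $e$ letters. For such an $I$, let $D_I$ be a thin disk neighborhood of the union of $D_1$ and the corresponding arcs.

\begin{lemma}\label{lem:TS}
Let $Q(w)$ be a polynomial of degree $a$ with critical values in the interior of $D_I$. For $\delta$ small, locally uniformly in $Q$, a smooth member of $|L|$ close to $\{h=Q(s/\delta)\}$ meets $E\cap h^{-1}(D_I)$ in a full subsurface $R_I$.
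\end{lemma}

\begin{proof}
The preimage $U$ of $D_I$ in $F_0$ is a disk, on which $h$ is topologically equivalent to a Morse polynomial of degree $e$. As $\delta\to0$, the functions $v_i(\delta w)$ become constant. So the subsurfaces $R_I$ are identified, in families, with the smoothings of
\[
\{(z,w)\in U\times\C: h(z)=Q(w)\}.
\]
Suppose first that $Q$ is a general polynomial with small critical values. Then $h(z)-Q(w)$ is topologically a morsification of $z^e-w^a$, and its level sets are obtained by adding constants to $Q$. Its vanishing cycles are therefore vanishing cycles for $|L|$. The singularity $z^e-w^a$ has genus at least $6$ and is not of type $A$ or $D$, so $R_I$ is full by (F4). Any other $Q$ is joined to such a one through polynomials with critical values in $D_I$.
\end{proof}

Applying the lemma to $Q=w^{a-1}(w-1)$ times a small constant shows that $S$ is a core. So $W$ is defined over the family $P$.

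\begin{lemma}\label{lem:fiber}
Let $y$ be near $x$, with $s(y)=\delta$ and $h(y)=c$, where $0<|\delta|\ll|c|\ll1$. Then $W$ has a section over $\{(p,q)\in P:y\in Z_{p,q}\}$. At some parameter, its value is the preferred point defined by a core $S'\supset S$ with $S'\setminus S$ connected.
\end{lemma}

\begin{proof}
In the coordinate $w=s/\delta$, the curves through $y$ are given by
\[
Q_\lambda(w)=w^{a-1}\bigl(c+\lambda(w-1)\bigr),\qquad\lambda\in\C\setminus\{c\}.
\]
Fix $\eta>0$ such that $Q_\lambda(w)\in D_1$ whenever $|\lambda|\le\eta$, $|w|\le4$ and $c$ is small.

Suppose first that $|\lambda|\le\eta$. Both $S$ and $y$ lie in the smoothing $N_\lambda$ of
\[
u^2=Q_\lambda(w)-v_1(\delta w),\qquad |w|<2.
\]
The right side has a zero of order $a-1$ at the origin, and at most one further zero in $|w|<3$. If there is none, $N_\lambda$ is $S$ with a collar. If there is one, the critical values of $Q_\lambda$ lie in $D_1$, and $N_\lambda\subset R_I$. In both cases paths in $N_\lambda$ define a preferred point of $W_y$, which varies continuously with $\lambda$. When the further zero lies in $|w|<2$, the surface $N_\lambda\setminus S$ is connected. This gives the last assertion.

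Suppose now that $|\lambda|\ge\eta$. The critical values of $Q_\lambda$ are $0$ and a value $\kappa(\lambda)$. As $c\to0$, the ratio $\kappa(\lambda)/\lambda$ tends uniformly to a nonzero constant. For $\delta$ small, the parts of the curves in $E$ form a locally trivial family over $\{|\lambda|\ge\eta\}$ minus $n-1$ points. At these points $\kappa(\lambda)$ is approximately $v_i(0)$, for $2\le i\le n$.

The fundamental group of this punctured region is generated by the circle $|\lambda|=\eta$ and one loop for each $i>1$. Along the $i^{th}$ loop, $\kappa$ runs out and back along the $i^{th}$ arc, and so stays in some $D_I$. Both $S$ and $y$ then remain in the full subsurface $R_I$. By (W2), the preferred point returns to itself.

The remaining singular members of the line are singular only outside $E$. Their monodromy does not affect paths in $E$, and so the section extends over the whole line.
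\end{proof}

\subsection{Extending over $X$} Put $X^\circ=X\setminus(M\cup F_0\cup F_\infty)$, and let
\[
\mathcal Z=\{(p,q,y)\in P\times X^\circ:y\in Z_{p,q}\}.
\]
This is Zariski open in an affine line bundle over $X^\circ$. The complement of $P$ contains only finitely many lines, so by (b) only finitely many fibers of $\mathcal Z\to X^\circ$ are empty. By \cite[Lemma 1.5(C)]{Nori}, for general $y$ the sequence
\[
\pi_1(\mathcal Z_y)\to\pi_1(\mathcal Z)\to\pi_1(X^\circ)\to1
\]
is exact. Hence the component of $W$ containing the section of Lemma~\ref{lem:fiber} is pulled back from a connected covering of $X^\circ$.

A general $Z_{p,q}$ crosses each component of $M\cup F_0\cup F_\infty$ transversely at a smooth point other than $x$. For $M$ this is (a). For $F_0$ there are $e-2\ge1$ such points. For $F_\infty$ it holds because $q$ is general. So each meridian is represented by a small loop in $Z_{p,q}\setminus\{x\}$, and acts trivially on $W$.

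The covering of $X^\circ$ therefore extends to $X$, and it has degree one. We obtain a section of $W$. By the last assertion of Lemma~\ref{lem:fiber}, it passes through the preferred points over every component of $\partial S$. Proposition~\ref{prop:criterion} now proves Theorem~\ref{thm:B} in case (ii). \qed

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $x$ be very general, and let $D\ni x$ be an irreducible curve. Then $D$ belongs to a pencil without fixed components whose general member is irreducible. This pencil induces a map $C\to\PP^1$ of degree at most $L\cdot D$. Since $C$ is not hyperelliptic, $L\cdot D\ge3$.

If $L\cdot D=3$, then $d_0\le4$, and so $d_j\le4$ for all $j$ by Lemma~\ref{lem:basic}(a). Thus $h^0(L-7D)\ge37-28>0$, and Theorem~\ref{thm:B}(ii) applies. It also applies if $L\cdot D\ge4$ and $L-6D$ is effective.

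Otherwise $H^0(L-6D)=0$ for every irreducible $D\ni x$. Lemmas~\ref{lem:count} and \ref{lem:net} then produce a net to which Theorem~\ref{thm:B}(i) applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Vanishing cycles are admissible by Step 3 in the proof of Proposition~\ref{prop:criterion}. The set of vanishing cycles is nonempty and invariant under $\Gamma_L=\Mod(C)[\phi_L]$. By (F2), this group is transitive on admissible curves.
\end{proof}

\begin{thebibliography}{BS25}

\bibitem[Ban]{Ban} I. Banerjee, \emph{A $\pi_1$ obstruction to having finite index monodromy and an unusual subgroup of infinite index in $\Mod(\Sigma_g)$}, Math. Ann. \textbf{392} (2025), 5045--5064.

\bibitem[BS24]{BS24} I. Banerjee and N. Salter, \emph{Monodromy and vanishing cycles for complete intersection curves}, arXiv:2408.06479. Numbering follows the version of November 2026.

\bibitem[BS25]{BS25} I. Banerjee and N. Salter, \emph{Monodromy and vanishing cycles for sufficiently ample linear systems on simply connected surfaces}, arXiv:2512.04018.

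\bibitem[CS]{CS} A. Calderon and N. Salter, \emph{Framed mapping class groups and the monodromy of strata of abelian differentials}, J. Eur. Math. Soc. \textbf{25} (2023), 4719--4790.

\bibitem[CL]{CL} R. Cr\'etois and L. Lang, \emph{The vanishing cycles of curves in toric surfaces I}, Compos. Math. \textbf{154} (2018), 1659--1697.

\bibitem[Don]{Don} S. K. Donaldson, \emph{Polynomials, vanishing cycles and Floer homology}, in Mathematics: frontiers and perspectives, Amer. Math. Soc., 2000, 55--64.

\bibitem[EL]{EL} L. Ein and R. Lazarsfeld, \emph{Seshadri constants on smooth surfaces}, Ast\'erisque \textbf{218} (1993), 177--186.

\bibitem[Lam]{Lam} K. Lamotke, \emph{The topology of complex projective varieties after S. Lefschetz}, Topology \textbf{20} (1981), 15--51.

\bibitem[Nor]{Nori} M. V. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{16} (1983), 305--344.

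\bibitem[PS]{PS} P. Portilla Cuadrado and N. Salter, \emph{Vanishing cycles, plane curve singularities and framed mapping class groups}, Geom. Topol. \textbf{25} (2021), 3179--3228.

\bibitem[Sal]{Sal} N. Salter, \emph{Monodromy and vanishing cycles in toric surfaces}, Invent. Math. \textbf{216} (2019), 153--213.

\end{thebibliography}

\end{document}
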